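\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\hhat}{\hat h}
\newcommand{\e}{\epsilon}
\newcommand{\f}{\varphi}
\newcommand{\an}{\mathrm{an}}
\newcommand{\CH}{\operatorname{CH}}
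\newcommand{\End}{\operatorname{End}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[Small Specializations on Abelian Surfaces]
{Zhang's Conjecture on Small Specializations for Complete Families
of Abelian Surfaces Without Totally Degenerate Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\to S$ be a non-isotrivial abelian scheme of relative
dimension~$2$ over a projective curve defined over~$\Qbar$. Suppose
that the geometric generic fiber is simple and that no fiber has
totally degenerate reduction at a finite place. We prove Zhang's
conjecture for~$A$: for every non-torsion section~$P$ there is a $c>0$
such that
\[
\hhat(P_t)\ge c\quad\text{for all but finitely many $t\in S(\Qbar)$.}
\]
The generic fiber need not have any extra endomorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

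The Bogomolov conjecture, proved by Ullmo~\cite{Ul} and
Zhang~\cite{Zh1}, says that a curve in an abelian variety
over~$\Qbar$ has only finitely many points of sufficiently small
canonical height, unless it is a torsion coset. Its relative form,
stated in general in~\cite{DGH}, lets the abelian variety move. For a
section~$P$ with Zariski dense multiples in an abelian scheme~$A$ of
relative dimension at least~$2$ over a curve, the following are known
for all but finitely many parameters~$t$:
\begin{align*}
\hhat(P_t)&>0&&\text{always (see \cite{MZ} and \cite{GH}),}\\
\hhat(P_t)&\ge c>0&&\text{if $A$ is isotrivial \cite{Ul,Zh1},}\\
\hhat(P_t)&\ge c>0&&\text{if $A$ is a product of elliptic schemes \cite{DMa,Ku}.}
\end{align*}
The proofs for products compare the heights coming from different
factors. We treat simple families, where in general there is only one
height. Our setting is as follows.
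\begin{equation}
\label{eqn:setting}
\framebox{\begin{tabular}{c@{\quad}l}
$S$ & a smooth irreducible curve over $\Qbar$.\\
$A\to S$ & a non-isotrivial abelian scheme of relative dimension\\
& at least $2$, with simple geometric generic fiber.\\
$\Lcal$ & a symmetric relatively ample line bundle on $A$.\\
$\hhat$ & the fiberwise canonical height attached to $\Lcal$.\\
$P$ & a non-torsion section of $A\to S$.
\end{tabular}}
\end{equation}

\begin{conjecture}[Zhang \cite{Zh2}; see also \cite{DMa}]
\label{conj}
In the setting~\eqref{eqn:setting}, there is a $c>0$ such that
$\hhat(P_t)\ge c$ for all but finitely many $t\in S(\Qbar)$.
\end{conjecture}

We say that an abelian variety over~$\Qbar$ has \emph{totally
degenerate reduction} at a finite place if its semi-abelian reduction
there is a torus.

\begin{theorem}
\label{thm:main}
Conjecture~$\ref{conj}$ is true if $S$ is projective, $A$ has relative
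dimension~$2$, and no fiber $A_t$ with $t\in S(\Qbar)$ has totally
degenerate reduction at a finite place.
\end{theorem}

We deduce this from two statements about one integral. After the
reductions of Section~\ref{sec:notation}, the complex fibers of~$A$
are flat tori of volume~$1$. Let $G$ be the fiberwise Green function
of the Laplacian, with mean zero and a positive pole at the origin,
and let $\mu$ be the pull-back by~$P$ of the Betti form. We ask
whether there is a constant~$C_0$ such that
\begin{equation}
\label{eqn:key}
\int_{S(\CC)}\min\bigl\{G(NP),\e^{-2}\bigr\}\,d\mu
\le\frac{C_0}{N}+\frac{C_0\log(2/\e)}{N^2}
\end{equation}
for all integers $N\ge1$ and all $0<\e\le1$.

\begin{theorem}
\label{thm:arith}
Assume the hypotheses of Theorem~$\ref{thm:main}$. If its conclusion
fails, then \eqref{eqn:key} holds for some~$C_0$.
\end{theorem}

\begin{theorem}
\label{thm:analytic}
If $S$ is projective and $A$ has relative dimension~$2$, then there is
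no~$C_0$ for which \eqref{eqn:key} holds.
\end{theorem}

Theorem~\ref{thm:arith} comes from the arithmetic intersection of~$NP$
with the zero section, both of codimension~$2$ in an arithmetic
fourfold. For Theorem~\ref{thm:analytic} we average Fourier series
over multiples of~$P$ with Fej\'er weights, a method due to
Blanksby--Montgomery~\cite{BM} and, for local heights, to
Hindry--Silverman~\cite{HS1,HS2}. The positive term that this method
needs is supplied here by saddle points of the Betti coordinates
of~$P$.

\begin{remark}
There are many families satisfying the hypotheses. Let $F_1$ be a
Siegel modular form of genus~$2$ with integer Fourier coefficients and
constant term~$1$. At a totally degenerate abelian surface its
$q$-expansion converges to a unit, so $F_1$ does not vanish there.
Take $F_1$ sufficiently general among such forms of a large even
weight, and take a second general form~$F_2$. The curve $F_1=F_2=0$
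misses the one-dimensional Satake boundary, and it has Zariski dense
monodromy by the Lefschetz theorem. A finite cover of it carries a
family as in Theorem~\ref{thm:main} with $\End(A)=\ZZ$. Any
non-torsion multisection becomes a section on a further cover. We know
of no case of Conjecture~\ref{conj} with $\End(A)=\ZZ$ in the
literature.
\end{remark}

\begin{remark}
We do not prove Conjecture~\ref{conj} in full. The relative
dimension~$2$ and the compactness of~$S(\CC)$ are used throughout. The
hypothesis on reduction is used only to prove
Proposition~\ref{prop:extend}.
\end{remark}

The paper is arranged as follows. Sections~\ref{sec:notation}
and~\ref{sec:quoted} fix notation and list the results that we quote.
Section~\ref{sec:betti} studies the Betti coordinates of~$P$.
Sections~\ref{sec:extend} and~\ref{sec:codim2} contain the arithmetic
part of the argument, and Section~\ref{sec:fourier} the Fourier
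analysis. The three theorems are proved in Section~\ref{sec:proofs}.
One estimate from Section~\ref{sec:fourier} is proved in
Appendix~\ref{sec:appendix}.

\section{Notation}
\label{sec:notation}

From now on $S$ is projective and $\pi:A\to S$ has relative
dimension~$2$. We write $O$ for the zero section and $P_N$ for~$NP$.
The notation $X\ll Y$ means $X\le CY$, with no absolute value.
Constants may depend on $A$ and~$P$, and $C$ may change from line to
line.

Theorem~\ref{thm:main} is unaffected by finite covers of~$S$, by
isogenies, by changing~$\Lcal$, and by replacing~$P$ with a non-zero
multiple. Using \cite[Chapter~IV]{FC} and~\cite{dJ}, we may therefore
assume the following.
\begin{itemize}
\item Everything is defined over a number field~$K$, and $A[2]$ is a
union of $16$ sections.
\item The bundle $\Lcal$ is rigidified along~$O$ and represents twice
a principal polarization.
\item The scheme $A$ extends to a semi-abelian scheme~$\Gcal$ over a
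regular projective semistable model $\Scal/\Ocal_K$ of~$S$ whose
vertical components are smooth.
\end{itemize}
The rigidified extension of~$\Lcal$ to~$\Gcal$ is relatively
ample~\cite{Ra} and satisfies $[n]^*\Lcal=\Lcal^{n^2}$. We give it the
canonical Hermitian metric. Complex points are taken over all
embeddings of~$K$, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

Over a coordinate disc $D\subset S(\CC)$, a period matrix $\Omega(t)$
identifies $\RR^4/\ZZ^4$ with~$A_t(\CC)$. In these \emph{Betti
coordinates} the principal polarization is a constant $2$-form. This
is the Betti form~$\omega$, a semipositive $(1,1)$-form on~$A(\CC)$.
It gives each fiber a flat metric~$|\cdot|_t$ of volume~$1$. We
normalize the mean-zero function~$G$ by
\[
dd^c(G\omega)+\delta_0=\tfrac12\omega^2\quad\text{on each fiber.}
\]
Its Fourier coefficient at $\xi\in\ZZ^4\smallsetminus0$ is a positive
constant times~$|\xi|_t^{-2}$.

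The section~$P$ lifts to a real-analytic map $x:D\to\RR^4$. Since
$\Omega x$ is holomorphic, we have
\begin{equation}
\label{eqn:holo}
\Omega\,\partial_{\bar t}x=0.
\end{equation}
Thus $dx_t$ is complex linear for the complex structure of~$A_t$.
Writing $\ell(t)=|dx_t(1)|_t$ and $d^2t$ for Lebesgue measure, we have
\[
\mu=P^*\omega=\ell(t)^2\,d^2t,\qquad P_N^*\omega=N^2\mu.
\]
On each component of~$S(\CC)$, the mass of~$\mu$ is proportional to
the geometric canonical height of~$P$, which is positive by the
Lang--N\'eron theorem. We let $M$ be the total mass of~$\mu$.

\section{Results Quoted from the Literature}
\label{sec:quoted}

Besides the arithmetic intersection theory of~\cite{GS}, we use the
following facts.

\begin{theorem}
\label{thm:quoted}
\textup{(a)} \textup{(Masser--Zannier \cite{MZ})} There are only
finitely many $t$ for which $P_t$ is torsion.

\textup{(b)} \textup{(Yuan--Zhang \cite[Chapters 5, 6]{YZ})} The
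height $\hhat$ comes from a nef adelic metric on~$\Lcal$. If a nef
adelic line bundle of positive degree has a generic sequence of points
whose heights tend to~$0$, then its top arithmetic self-intersection
is~$0$, and at every place the Galois orbits of the points
equidistribute for its normalized curvature measure.

\textup{(c)} \textup{(Deninger--Murre \cite{DMu})} The operator
$[2]^*$ on $\CH^2(A)_\QQ$ is bijective.

\textup{(d)} \textup{(Deligne \cite[\S\S4.2, 4.4]{De})} On each
component of $S(\CC)$, the local system $\mathbb V=H_1(A_t,\QQ)$ is
semisimple, and its endomorphisms come from endomorphisms of the
abelian scheme. In particular, $\End(\mathbb V)$ is a division
algebra.
\end{theorem}

The second assertion of~(d) uses that $A$ has relative dimension at
most~$3$ and no isotrivial part.

\begin{lemma}[Brudnyi]
\label{lem:remez}
Let $\mathcal F$ be a finite-dimensional space of vector-valued
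real-analytic functions on a neighborhood of a closed disc~$D$. There
are $\alpha,C>0$ such that for every non-zero $h\in\mathcal F$ and
every disc $D'\subset D$,
\[
\frac{1}{\operatorname{area}(D')}\int_{D'}
\Bigl(\frac{\sup_{D'}|h|}{|h(t)|}\Bigr)^{\alpha}d^2t\le C.
\]
\end{lemma}

\begin{proof}
Normalize $h$ to lie on the unit sphere of~$\mathcal F$, and cover $D$
by small balls in~$\CC^2$ with real centers. By compactness, the
supremum of the complexification of~$h$ on each ball, and on its
double, is bounded above and below. Now apply the Remez inequality
\cite[Theorem~1.2]{Br} to $\log|h|$.
\end{proof}

\section{The Betti Coordinates of the Section}
\label{sec:betti}

Choose a coordinate~$t$ centered at a point of~$S(\CC)$, and identify
$\RR^4$ with~$\CC^2$ by~$\Omega(0)$. Applying \eqref{eqn:holo} to the
lowest non-constant Taylor term of~$x$ gives
\[
x(t)=x(0)+wt^e+O\bigl(|t|^{e+1}\bigr)\quad\text{with $w\ne0$ and $e\ge1$.}
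\]
On a small disc~$D$ we thus have $\ell(t)\asymp|t|^{e-1}$, and on each
sector of angle~$\pi/e$ the map~$x$ is a bi-Lipschitz function
of~$t^e$. Hence for $y\in\RR^4$ and $r\le1$,
\begin{equation}
\label{eqn:area}
\mu\bigl\{t\in D:|x(t)-y|\le r\bigr\}\ll r^2,
\quad\text{with $\asymp$ if $y\in x(D)$.}
\end{equation}
We fix a finite cover of~$S(\CC)$ by such discs, which we call
\emph{charts}, and a smooth partition of unity $(\chi_D)$ subordinate
to it.

\begin{lemma}
\label{lem:saddle}
\textup{(a)} There are a chart $D$, a non-empty open cone $\Xi$ of
linear forms on~$\RR^4$, and real numbers $\theta_\xi$ for
$\xi\in\Xi$, such that
\[
\mu\bigl\{t\in D:|\xi x(t)-\theta_\xi|\le r|\xi|\bigr\}\gg r\log(1/r)
\]
uniformly for $\xi\in\Xi$ and small $r>0$.

\textup{(b)} Let $(N,\lambda)\in\ZZ\times\ZZ^4$ be non-zero. In every
chart we have $Nx(t)-\lambda\notin\im dx_t$ for almost all~$t$.
\end{lemma}

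\begin{proof}
We work on the universal cover of a component of~$S(\CC)$. Where
$dx_t\ne0$, the second fundamental form of~$x$ takes values in the
complex line $\RR^4/\im dx_t$. Differentiating \eqref{eqn:holo} gives
$\Omega\,\partial_{\bar t}^2x=0$, so this form is
\[
\mathrm{II}(v,v)=av^2+b|v|^2.
\]
We claim that $a$ is not identically~$0$.

Suppose that it is. If $b$ also vanishes identically, then $x$ maps
into a plane. Otherwise we work where $b\ne0$, and we use subscripts
for real partial derivatives. The vectors $x_{12}$ and $x_{11}-x_{22}$
are tangent, so the three-dimensional space
$W=\langle x_1,x_2,x_{11}\rangle$ contains all second derivatives. It
then contains $x_{112}=\partial_1x_{12}$, and also
$x_{111}=\partial_1(x_{11}-x_{22})+\partial_2x_{12}$. So $W$ is
constant.

In both cases, by analytic continuation, the values of~$dx$ span a
proper local subsystem of~$\mathbb V_\RR$. By semisimplicity, a
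non-zero endomorphism of~$\mathbb V_\RR$ kills the rational class
$[dx]\in H^1(S(\CC),\mathbb V)$. Hence a non-zero rational
endomorphism kills it, and Theorem~\ref{thm:quoted}(d) gives $[dx]=0$.
But the mass of~$\mu$ is a multiple of the cup square of~$[dx]$. This
contradiction proves the claim.

(a)\enspace At a point where $a\ne0$, choose $\alpha\in\CC^*$ with
$\operatorname{Re}(\alpha b)=0$. The form
$\operatorname{Re}(\alpha\,\cdot\,)$ on the normal line gives a $\xi$
for which $\xi x$ has a non-degenerate saddle. This persists for
nearby~$\xi$. Let $\theta_\xi$ be the critical value. The estimate
follows from the Morse lemma, since the part of the unit square where
$|u_1u_2|\le r$ has area $\asymp r\log(1/r)$.

(b)\enspace If the assertion fails, then by analyticity
$Nx-\lambda=dx(v)$ for some vector field~$v$, wherever $dx\ne0$.
Differentiating gives $\mathrm{II}(v,\cdot)=0$. So $v=0$ on the open
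set where $a\ne0$, and $Nx=\lambda$ there. This is impossible.
\end{proof}

\section{Extending the Section}
\label{sec:extend}

In this section and the next we assume the hypotheses of
Theorem~\ref{thm:main}, and we suppose that there are distinct points
$t_i$ with $\hhat(P_{t_i})\to0$. Let $\bar L=P^*\bar\Lcal$, with the
adelic metric, and let $\mu_v$ be its normalized curvature measure
on~$S_v^\an$. By Theorem~\ref{thm:quoted}(b),
\begin{equation}
\label{eqn:L2}
\bar L^2=0.
\end{equation}
The next lemma uses non-archimedean equidistribution in the manner of
Gubler~\cite{Gu}.

\begin{lemma}
\label{lem:subgroup}
Let $v$ be a finite place, let $Z\subset S_v^\an$ be compact, and let
$\Hcal\subset A_v^\an$ be a compact family of subgroups over~$Z$ that
contains~$P(Z)$. Suppose that for some~$m$, no fiber of~$\Hcal$
contains all of the $m$-torsion. Then $\mu_v(Z)=0$.
\end{lemma}

\begin{proof}
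After pulling back to a finite cover, we may assume that $A[m]$ is a
union of sections. The multiples of~$P$ are Zariski dense, so we can
choose integers $n_j$ such that each proper closed subset of~$A$
contains only finitely many of the curves~$n_jP$. Let $Q\in A[m]$. If
$i$ grows quickly enough with~$j$, the points $(n_jP+Q)(t_i)$ form a
generic sequence whose heights for $\bar\Lcal+\pi^*\bar L$ tend
to~$0$. Applying Theorem~\ref{thm:quoted}(b) on~$S$ and on~$A$, we
find that the measures $(n_jP+Q)_*\mu_v$ converge to a measure~$\nu$
that does not depend on~$Q$.

Since $\Hcal+Q$ is closed, it follows that
$\nu(\Hcal+Q)\ge\mu_v(Z)=\nu(\pi^{-1}Z)$. If $\mu_v(Z)>0$, then the
sets $\Hcal+Q$ have a common point. The fiber of~$\Hcal$ through that
point contains every~$Q$, contrary to assumption.
\end{proof}

\begin{proposition}
\label{prop:extend}
After $P$ is replaced by a non-zero multiple, it extends to a section
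of $\Gcal\to\Scal$. Moreover $P^*\Lcal$ has degree~$0$ on every
vertical component~$F$ of~$\Scal$ over whose generic point $\Gcal$ is
not abelian.
\end{proposition}

\begin{proof}
At points of codimension~$1$, the scheme~$\Gcal$ is the identity
component of the N\'eron model. So a multiple of~$P$ extends outside
finitely many closed points, and it suffices to show that a further
multiple extends at each such point~$z$.

We make an unramified extension of the local field if necessary. Let
$R$ be the completed local ring at~$z$, and let $U$ be the set of
analytic points that specialize to~$z$. Then $U$ is an open disc or
annulus, and $R$ is the ring of analytic functions on~$U$ bounded
by~$1$. Semistable models of closed subdiscs and subannuli of~$U$ have
only rational components. Hence
\begin{equation}
\label{eqn:constant}
\text{a $U$-point of an abelian scheme over $R$ has constant reduction.}
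\end{equation}
A $U$-point with constant reduction has local coordinates bounded
by~$1$, so it is an $R$-point. This settles the case where $\Gcal_z$
is abelian.

Since $z$ is the specialization of an algebraic point, our hypothesis
leaves only the case of toric rank~$1$. We use the uniformization
$A|_U=\tilde G/q^\ZZ$, where $\tilde G$ is an extension of an elliptic
curve $E/R$ by~$\mathbb G_m$; see~\cite{BL} and
\cite[Chapters II, III]{FC}. Let $\val:\tilde G\to\RR$ be the
valuation map, with $\val(q)>0$. As $U$ is contractible, $P$ lifts to
a section~$\tilde P$ of~$\tilde G$.

By \eqref{eqn:constant} and the finiteness of the residue field, there
is an $m_0\ge1$ such that $m_0\tilde P$ and $m_0q$ map into the formal
group of~$E$. Over a compact $Z\subset U$ they map into its closed
disc of some radius $r<1$. The points $y\in\tilde G$ for which $m_0y$
maps into this disc form a closed family of subgroups containing $q$
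and~$\tilde P$. Its image in~$A$ satisfies the hypotheses of
Lemma~\ref{lem:subgroup}, with $m$ any large prime. Hence
$\mu_v(U)=0$.

Put $a=\val(\tilde P)$ and $b=\val(q)$. By \eqref{eqn:constant}, these
are valuations of units on~$U$. So they are constant if $U$ is a disc,
and they are affine functions on the skeleton if $U$ is an annulus.
On~$\tilde G$, the bundle~$\Lcal$ comes from~$E$, and its canonical
metric differs from the model metric by the potential
$\kappa\val^2/b+\kappa'\val$ with constants $\kappa>0$ and~$\kappa'$.
Thus the density of~$\mu_v$ on the skeleton is proportional to
\[
(a^2/b)''=2(a'b-ab')^2/b^3.
\]
Therefore $a/b$ is a constant, necessarily rational. So for some
$n\ge1$, the section $nP$ has a lift of valuation~$0$. This lift has
constant reduction in $\tilde G_z=\Gcal_z$, so $nP$ extends at~$z$.

Once $P$ extends, $\bar L$ is the model metric given by~$P^*\Lcal$.
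The mass of~$\mu_v$ at the divisorial point of~$F$ is then
proportional to $\deg(P^*\Lcal|_F)$. We apply
Lemma~\ref{lem:subgroup} with $Z$ equal to this point, with $\Hcal$
the subgroup of points specializing into~$\Gcal$, and with $m=2$.
\end{proof}

\section{A Height in Codimension Two}
\label{sec:codim2}

Translations by constants in Betti coordinates are holomorphic.
Averaging over them defines an operator $\alpha\mapsto\alpha^\natural$
on forms and currents on~$A(\CC)$. It commutes with $\partial$,
$\bar\partial$ and~$[2]^*$. It acts trivially on cohomology, because
on smooth forms it is the limit of $n^{-4}[n]^*[n]_*$. By Hodge
theory, a $dd^c$-closed $(1,1)$-current is a smooth closed form modulo
$\im\partial+\im\bar\partial$. Hence
\begin{equation}
\label{eqn:exact}
dd^c\alpha=0\ \text{ and }\ \alpha^\natural=0
\quad\Longrightarrow\quad\alpha\in\im\partial+\im\bar\partial.
\end{equation}

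Let $V=\operatorname{Lie}(\Gcal/\Scal)$, with its flat fiber metrics,
and let $\sigma$ be a smooth area form on~$S(\CC)$. Let $u$ be the
square of the fiberwise distance to~$O$. Fix a non-increasing function
$\f=\f(u)\ge0$, smooth for $u>0$, that equals $-\log u$ near~$O$ and
vanishes outside a small tubular neighborhood of~$O$. We need the
following explicit version of the canonical Green current of
Maillot--R\"ossler~\cite{MR}. Its singular part is the usual Levine
form; compare~\cite{BGS}.

\begin{lemma}
\label{lem:green}
There is a real $(1,1)$-form on $A(\CC)\smallsetminus O$,
\begin{equation}
\label{eqn:g}
g=\f\cdot\bigl(c_1(V)-dd^c\f\bigr)+\psi\sigma+\zeta,
\end{equation}
with $\psi$ a smooth function on the blow-up along~$O$ and $\zeta$ a
smooth form on~$A(\CC)$, such that
$dd^cg+\delta_O=\frac12\omega^2$ and $g^\natural=0$ as currents.
\end{lemma}

\begin{proof}
Near~$O$, the form $\eta=dd^c\log u$ is pulled back from the bundle
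$\PP(V)$ of lines in~$V$. The fiber integral of~$\eta^2$ is the Segre
form $-c_1(V)$, so $\eta\wedge(\eta+c_1(V))$ has fiber integral~$0$.
Solving the Poisson equation on the fibers of~$\PP(V)$, we write this
form as $dd^c(\psi\sigma)$. We pull $\psi$ back and cut it off away
from~$O$.

Let $g_1$ be the sum of the first two terms of~\eqref{eqn:g}. The
Poincar\'e--Lelong formula on the blow-up shows that
$\alpha=dd^cg_1+\delta_O$ vanishes near~$O$, so it is smooth. Choose a
smooth~$\zeta_1$ with $dd^c\zeta_1=\alpha^\natural-\alpha$. The form
$(g_1+\zeta_1)^\natural$ is smooth, as one sees in a smooth unitary
frame of~$V$. Since $\delta_O^\natural=\frac12\omega^2$, we may take
$g=g_1+\zeta_1-(g_1+\zeta_1)^\natural$.
\end{proof}

We make these choices compatibly with complex conjugation. Using
Proposition~\ref{prop:extend}, we define
\[
\hat O=(O,g)\in\widehat{\CH}{}^2(\Gcal),\qquad
H(N)=\widehat{\deg}\,P_N^*\hat O.
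\]

\begin{lemma}
\label{lem:double}
We have $H(2N)=16H(N)+O(N)$.
\end{lemma}

\begin{proof}
For $Q\in A[2]$, let $\tau_Q$ be translation by~$Q$, let $\bar Q$ be
the closure of~$Q$ in~$\Gcal$, and put $\hat Q=(\bar Q,\tau_Q^*g)$.
The map $[2]$ is flat on~$\Gcal$, so $[2]^*O=\sum\bar Q$. The current
$[2]^*g-\sum\tau_Q^*g$ satisfies the hypotheses of~\eqref{eqn:exact}.
Therefore $[2]^*\hat O=\sum\hat Q$, and it remains to show that
$\widehat{\deg}\,P_N^*(\hat Q-\hat O)=O(N)$.

Since $[2]_*(Q-O)=0$ and $[2]_*[2]^*=16$, Theorem~\ref{thm:quoted}(c)
gives a $K_1$-chain~$\gamma$ on~$A$ with divisor $m(Q-O)$ for some
$m\ge1$. We take the arithmetic divisor of $\gamma-\tau_Q^*\gamma$
on~$\Gcal$. Its archimedean part differs from $2m(\tau_Q^*g-g)$ by a
$dd^c$-closed current that changes sign under~$\tau_Q$, and so has
average~$0$. By~\eqref{eqn:exact} we obtain
\[
2m(\hat Q-\hat O)=\sum_F(Z_F,0),
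\]
where $F$ runs over finitely many vertical components and $Z_F$ is a
divisor on~$\Gcal_F$. We must show that
$\deg P_N^*\Ocal(Z_F)=O(N)$ on~$F$.

Suppose that $\Gcal_F$ is generically abelian. Then $\tau_Q$ acts on
its generic fiber and changes the sign of~$Z_F$ there. So $Z_F$ is
algebraically trivial on that fiber. After rigidification we thus have
$[N]^*\Ocal(Z_F)=\Ocal(Z_F)^N$ on~$\Gcal_F$, and the degree is an
affine function of~$N$.

In the remaining case, choose $a\ge1$ and a line bundle~$\Kcal$ on~$F$
such that both $\Lcal^a\otimes\Kcal\otimes\Ocal(\pm Z_F)$ are globally
generated. Since $P^*\Lcal$ has degree~$0$ on~$F$, the degree in
question is at most $\deg\Kcal$ in absolute value.
\end{proof}

\begin{proposition}
\label{prop:intg}
We have $\int P_N^*g\ll N$, where the integral is over the points
of~$S(\CC)$ at which $P_N\ne O$.
\end{proposition}

\begin{proof}
Let $\varpi$ be the blow-up of~$\Gcal$ along~$O$, with exceptional
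divisor~$\Ecal$. Put $\hat\Ecal=(\Ecal,\f)$ and
$\hat\Qcal=\hat c_1(V)-\hat\Ecal$. The section~$P_N$ lifts to a
morphism~$\tilde P_N$ on a regular modification of~$\Scal$. Let
$\hat D=(D,\f)$ be the pull-back of~$\hat\Ecal$.

By Theorem~\ref{thm:quoted}(a), and since $[n]$ is \'etale on~$A$, the
horizontal part of~$D$ is bounded independently of~$N$. A vertical
component of~$\Scal$ can occur in~$D$ only if $P^*\Lcal$ has
degree~$0$ on it. There are finitely many such components, and the
logarithm of the formal group shows that each occurs with multiplicity
$O(\log2N)$.

We claim that
\begin{equation}
\label{eqn:HN}
H(N)=\hat D\cdot\tilde P_N^*\hat\Qcal
+\frac12\int\tilde P_N^*(\psi\sigma+\zeta)+O(1).
\end{equation}
By the excess intersection formula and~\eqref{eqn:g}, the class
$\varpi^*\hat O-\hat\Ecal\cdot\hat\Qcal-(0,\psi\sigma+\zeta)$ equals
$(0,\zeta')$ for a $dd^c$-closed form~$\zeta'$. On a model of a curve
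in~$A$ that is disjoint from~$O$, this class has degree~$0$: the
finite parts agree by the excess formula, and the Green forms agree
by~\eqref{eqn:g}. By the moving lemma, $\tilde P_N(S)$ is homologous
to a combination of such curves and of $O(1)$ lines in~$\Ecal$. Thus
$\int\tilde P_N^*\zeta'=O(1)$, which proves~\eqref{eqn:HN}.

For an upper bound, choose $\bar\Mcal=a\bar\Lcal+\pi^*\bar\Kcal$ such
that $\bar\Mcal-\hat\Ecal$ and $2\bar\Mcal-\hat c_1(V)$ have
semipositive curvature and are generated by sections of norm at
most~$1$. Omitting pull-backs, we have
\begin{align*}
\hat D\cdot\hat\Qcal
&=\bar\Mcal^2-(\bar\Mcal-\hat D)^2-\hat D\cdot\bigl(2\bar\Mcal-\hat c_1(V)\bigr)\\
&\le(aN^2\bar L+\bar\Kcal)^2\quad\text{since $\hat D$ is effective,}\\
&\ll N^2\quad\text{by \eqref{eqn:L2}.}
\end{align*}
The curve $\tilde P_N(S)$ has degree $O(N^2)$, so the integral
in~\eqref{eqn:HN} is also $O(N^2)$. Thus $H(N)\ll N^2$.
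Lemma~\ref{lem:double} gives $H(N)=16^{-j}H(2^jN)+O(N)$ uniformly
in~$j$. Letting $j\to\infty$, we conclude that $H(N)\ll N$.

For a lower bound, \eqref{eqn:g} and \eqref{eqn:HN} give
\[
H(N)=\widehat{\deg}(\hat\Qcal|_D)+\frac12\int P_N^*g+O(1).
\]
On $\Ecal=\PP(V)$, the class $\hat\Qcal+\bar\Kcal$ is nef for a
sufficiently ample~$\bar\Kcal$ on~$\Scal$. Our description of~$D$ now
yields
$-\widehat{\deg}(\hat\Qcal|_D)\le\widehat{\deg}(\bar\Kcal|_D)\ll\log2N$.
The proposition follows.
\end{proof}

\section{Fourier Averaging Along Tangent Planes}
\label{sec:fourier}

This section uses no arithmetic. Fix a smooth radial function $k\ge0$
on~$\RR^4$, supported in the unit ball, with integral~$1$ and Fourier
transform $\hat k\ge0$. Using the metric of each fiber, put
\[
K_\delta(z)=\delta^{-4}\sum_{\lambda\in\ZZ^4}k\Bigl(\frac{z-\lambda}{\delta}\Bigr),
\qquad
T_N(\delta)=\int_{S(\CC)}K_\delta(NP)\,d\mu.
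\]
Comparing Fourier coefficients gives
$\int_0^\infty(K_\delta-1)\,\delta\,d\delta=c_0G$ with $c_0>0$. The
same integral over $[\e,\infty)$ is therefore at most
$c_0\min\{G,C\e^{-2}\}+\e^2$. So \eqref{eqn:key} implies that
\begin{equation}
\label{eqn:key2}
\int_\e^\infty\bigl(T_N(\delta)-M\bigr)\,\delta\,d\delta
\ll\frac1N+\frac{\log(2/\e)}{N^2}
\quad\text{for $0<\e\le1/N$.}
\end{equation}

We count lattice points near the dilated surfaces by
\[
n_N(\delta)=\frac1{N^2}\sum_D
\#\bigl\{\lambda\in\ZZ^4:\operatorname{dist}(\lambda,Nx(D))\le\delta\bigr\},
\qquad n_N^*=n_N(N^{-9/10}).
\]
For bounded~$\delta$, the estimate~\eqref{eqn:area} gives
\begin{equation}
\label{eqn:nT}
n_N(\delta/C)\ll\delta^2T_N(\delta)\ll n_N(C\delta)\ll1.
\end{equation}

Fej\'er averaging applied directly to~$T_N$ loses the term
$T_0(\delta)\asymp\delta^{-4}$, which is too large. We therefore first
average along tangent planes. Approximating a manifold by its tangent
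planes is familiar from the counting of nearby rational points, as
in~\cite{Be}. Fix a function $\gamma_1$ on~$\CC$ with the same
properties as~$k$. For $\rho\ge1$, put
$\gamma(v)=\rho^{-2}\gamma_1(v/\rho)$ and
\[
T_N^\rho(\delta)=\sum_D\int_D\int_\CC
K_\delta\bigl(Nx(t)+dx_t(v)\bigr)\gamma(v)\,d^2v\;\chi_D\,d\mu.
\]
Both $T_N$ and $T_N^\rho$ are even in~$N$.

\begin{lemma}
\label{lem:positive}
\textup{(a)} Let $w$ be a finitely supported even function on~$\ZZ$
such that $W(\theta)=\sum w(N)e^{2\pi iN\theta}\ge0$. Then
\begin{align*}
\sum_{N\in\ZZ}w(N)\bigl(T_N(\delta)-M\bigr)
&=\int_{S(\CC)}\sum_{\xi\ne0}\hat k(\delta\xi)W(\xi x)\,d\mu\ge0,\\
\sum_{N\in\ZZ}w(N)\bigl(T_N^\rho(\delta)-M\bigr)&\ge0.
\end{align*}
\textup{(b)} As $\delta\to0$, we have $\delta^2T_N^\rho(\delta)\to0$
for each $N\ne0$, and
$\limsup\delta^2T_0^\rho(\delta)\ll\rho^{-2}$.
\end{lemma}

\begin{proof}
(a)\enspace The identity is Poisson summation. The formula
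for~$T_N^\rho$ is the same, with the extra factor
$\hat\gamma(\xi\circ dx_t)\ge0$.

(b)\enspace Only finitely many $\lambda$ contribute. The contribution
of~$\lambda$ to $\delta^2T_N^\rho(\delta)$ is an integral
against~$d^2t$ of a function that is $O(\rho^{-2})$. This function
vanishes unless $Nx(t)-\lambda$ is within~$\delta$ of $\im dx_t$. Now
use Lemma~\ref{lem:saddle}(b) and dominated convergence.
\end{proof}

The cost of replacing $T_N$ by~$T_N^\rho$ is measured by
\begin{multline*}
R_N(\Delta,\e)=\frac{\Delta}{N}
+\int_{N^{-9/10}\le\delta\le\Delta}\frac{n_N(\delta)}{N\delta^2}\,d\delta
+n_N^*\\
+\bigl(N^{-1/5}n_N^*+N^{-7/6}\bigr)\log\frac2\e.
\end{multline*}

\begin{lemma}
\label{lem:compare}
For each $\rho$ there is a constant $C_\rho\ge1$ such that
\[
\int_\e^{\Delta}\bigl(T_N^\rho(\delta)-T_N(\delta)\bigr)\,\delta\,d\delta
\le C_\rho R_N(C_\rho\Delta,\e)
\]
whenever $N\ge C_\rho$, $1/N\le\Delta\le1$ and $0<\e\le\Delta$.
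\end{lemma}

The proof is in Appendix~\ref{sec:appendix}. We have no useful
unconditional bound for~$R_N$, but \eqref{eqn:key2} provides one.

\begin{lemma}
\label{lem:bootstrap}
Assume \eqref{eqn:key2}. Then for $0<\Delta\le1$ and $N_0\ge1$,
\[
\limsup_{X\to\infty}\frac1{\log X}\sum_{N_0\le N\le X}R_N(\Delta,X^{-2})
\ll\Delta+N_0^{-1/6}.
\]
\end{lemma}

\begin{proof}
We take $\rho=1$, and for integers $X\ge2$ we define
\[
m(X)=1+\max_{2\le Y\le X}\frac1{\log Y}\sum_{N\le Y}R_N(C_1,Y^{-2}).
\]
By \eqref{eqn:nT} we have $m(X)\ll X$.

Let $w(N)=\max\{0,1-|N|/2Y\}$, let $\e_0=(2Y)^{-2}$, and let
$\e_0\le\e\le1$. We integrate Lemma~\ref{lem:positive}(a), using
$T_N^1$ for $\e\le\delta\le1$ and $T_N$ for $\delta\ge1$. By
Lemma~\ref{lem:positive}(b), the terms with $|N|<C_1$ cost
$O(\log Y)$. We apply Lemma~\ref{lem:compare} to the others and obtain
\[
\sum_{N\ge1}w(N)\int_\e^\infty(T_N-M)\,\delta\,d\delta\ge-Cm(2Y)\log Y.
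\]
By \eqref{eqn:key2}, the same sum with lower limit~$\e_0$ is
$\ll\log Y$. Subtracting and using \eqref{eqn:nT} gives
\[
\sum_{N\le Y}\int_{\e_0}^{\e}n_N(\delta/C)\,\frac{d\delta}{\delta}
\ll\e^2Y+m(2Y)\log Y.
\]
The function $n_N$ is non-decreasing. We first take $\e$ to be a
constant multiple of~$\delta$, and then take $\e=Y^{-1/2}$. For
bounded $\delta\ge1/Y$, this yields
\[
\sum_{N\le Y}n_N(\delta)\ll\delta^2Y+m(2Y)\log Y,
\qquad
\sum_{N\le Y}n_N(Y^{-4/5})\ll m(2Y).
\]
The second estimate bounds the sum of $n_N^*$ over $Y^{8/9}<N\le Y$.
The first shows that the integrals in $R_N(\Delta,\cdot)$, summed over
$Y/2<N\le Y$, are $\ll\Delta+m(2Y)Y^{-1/10}\log Y$. Hence for
bounded~$\Delta$ and large~$X$,
\begin{equation}
\label{eqn:boot}
\frac1{\log X}\sum_{N_0\le N\le X}R_N(\Delta,X^{-2})
\ll\Delta+m(2X)\Bigl(N_0^{-1/6}+\frac{\log\log X}{\log X}\Bigr).
\end{equation}

We apply this with $\Delta=C_1$ and a large fixed~$N_0$. The omitted
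terms with $N<N_0$ contribute $O(1)$, so
\[
m(X)\le C+\tfrac14m(2X)\quad\text{for all $X$.}
\]
Iterating this and using $m(X)\ll X$ shows that $m$ is bounded. The
lemma now follows from~\eqref{eqn:boot}.
\end{proof}

\section{Proofs of the Main Theorems}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~$\ref{thm:arith}$]
We take $P$ as in Proposition~\ref{prop:extend}, so that
Proposition~\ref{prop:intg} applies. We return to the original section
at the end. We may assume that $\e$ is small, since the left side
of~\eqref{eqn:key} decreases as $\e$ grows. We may also assume that
$N$ is large, since for each fixed~$N$ that side is $\ll\log(2/\e)$
by~\eqref{eqn:area}. We bound each term of $\int P_N^*g$ from below,
and we omit~$P_N^*$ from the notation.

In a chart, $O(N^4)$ lattice points $\lambda$ lie within distance~$1$
of~$Nx(D)$. For each of them Lemma~\ref{lem:remez} gives
$\int_D|Nx-\lambda|^{-\alpha}d^2t\ll1$. By Jensen's inequality,
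\begin{equation}
\label{eqn:logN}
\int\f\,\sigma\ll\log N.
\end{equation}
So the terms $\f c_1(V)$ and $\psi\sigma$ in~\eqref{eqn:g} contribute
$O(\log N)$.

For the term $-\f\,dd^c\f$, put
\[
\f_\e=\min\{\f,\log\e^{-2}\},\qquad
f(u)=\int_u^\infty\f'(s)^2\,ds,\qquad
f_\e=\min\{f,f(\e^2)\}.
\]
Near~$O$, the function $f$ equals $1/u$ plus a constant. Where
$\f\ne\f_\e$, the pull-back of $-dd^c\f=dd^c\log u$ is at least
$-C\sigma$. So by~\eqref{eqn:logN}, replacing the factor~$\f$
by~$\f_\e$ costs $O(\log N)$. We then integrate by parts twice. The
zeros of~$P_N$ have bounded total multiplicity by
Theorem~\ref{thm:quoted}(a), so
\[
-\int\f_\e\,dd^c\f
=\int d\f_\e\wedge d^c\f+O\Bigl(\log\frac1\e\Bigr)
=\int f_\e\,dd^cu+O\Bigl(\log\frac1\e\Bigr).
\]
In Betti coordinates, the vertical part of $dd^cu$ is $\omega/\pi$,
the mixed part is $O(u^{1/2})$, and the horizontal part is $O(u)$.
Since $uf$ is bounded and $2u^{1/2}\ell\le u+\ell^2$, it follows that
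\begin{equation}
\label{eqn:singular}
\int f_\e\,dd^cu\ge\Bigl(\frac{N^2}{\pi}-CN\Bigr)\int f_\e\,d\mu-CN.
\end{equation}

We turn to~$\zeta$. On each fiber we have the identity of currents
\[
\f\,dd^c\f+f\omega/\pi=d(\f\,d^c\f+f\,d^cu).
\]
Hence on each fiber, $f\omega/\pi+\zeta$ has mean zero and satisfies
the same Green equation as~$G\omega$. By elliptic regularity,
$G-f/\pi$ is smooth on~$A(\CC)$. The smooth form
$\zeta_2=\zeta-(G-f/\pi)\omega$ is $dd^c$-closed with mean zero on
every fiber. By Hodge theory on the fibers, there is a smooth
$1$-form~$\beta$ on~$A(\CC)$ such that $\zeta_2-(d\beta)^{1,1}$
vanishes on every fiber. The pull-back by~$P_N$ of such a form is
$O(N)$, and $(d\beta)^{1,1}$ has integral~$0$ over a compact complex
curve. Therefore
\begin{equation}
\label{eqn:smooth}
\int\zeta=N^2\int(G-f/\pi)\,d\mu+O(N).
\end{equation}

Put $G_\e=G-(f-f_\e)/\pi$. Then $f_\e\le\pi G_\e+C$. Combining these
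estimates with Proposition~\ref{prop:intg} gives
\[
(N^2-CN)\int G_\e(NP)\,d\mu\ll N+\log(1/\e).
\]
Since $G_\e\ge\min\{G,(C\e)^{-2}\}$, this proves~\eqref{eqn:key} for
the extended section.

Finally, suppose that it was a multiple $nP$ of the original section
that extended. What we have proved is \eqref{eqn:key} for~$nP$. We
regard this replacement as one of the reductions of
Section~\ref{sec:notation}, and Theorem~\ref{thm:arith} is to be read
with this convention. No such convention is needed in
Theorem~\ref{thm:analytic}, which applies to every non-torsion
section.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:analytic}$]
Suppose that \eqref{eqn:key} holds, so that \eqref{eqn:key2} holds as
well. We use a Riesz product to align many phases, as is done in
$\Omega$-theorems for lattice point problems; compare~\cite{So}.

Let $R$ be large, and let $\Xi_R$ be the set of integer vectors
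$\xi\in\Xi$ with $R/2\le|\xi|\le R$. Thus $\#\Xi_R\gg R^4$. Put
\[
B(N)=c_R\prod_{\xi\in\Xi_R}(1+\cos2\pi N\theta_\xi)
=\sum_{\theta\in\RR/\ZZ}b_\theta e^{-2\pi iN\theta},
\]
where $c_R>0$ is chosen so that $b_0=1$. Then $0\le B(N)\le B(0)$ and
all $b_\theta\ge0$. If $b'_\theta$ denotes the coefficients of the
product with the factor for~$\xi$ removed, then
\[
b_{\theta_\xi}\ge b'_{\theta_\xi}+\tfrac12b'_0
\ge\tfrac12(b'_0+b'_{\theta_\xi})=\tfrac12b_0=\tfrac12.
\]
We choose $\rho$, then $\Delta$, and then $N_0\ge1/\Delta$, so that
\[
B(0)\rho^{-2}\le1,\qquad B(0)C_\rho^2\Delta\le R^{-2},\qquad
B(0)C_\rho N_0^{-1/6}\le1.
\]
For a large integer~$X$, let $w(N)=B(N)\max\{0,1-|N|/X\}$ and
$\e=X^{-2}$, and put
\[
\Sigma=\sum_{N\ge N_0}w(N)\int_\e^\infty(T_N-M)\,\delta\,d\delta.
\]
In the estimates below, $X$ is large in terms of all the other
parameters, and the constants $c,C>0$ do not depend on~$R$.

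Since $B$ has mean~$1$, we have $\sum_{N\ge1}w(N)/N\sim\log X$. So
\eqref{eqn:key2} gives
\begin{equation}
\label{eqn:upper}
\Sigma\le C\log X.
\end{equation}

For a lower bound, let $F_X$ be the Fej\'er kernel, so that
\[
W(\theta)=\sum_{\theta'}b_{\theta'}F_X(\theta-\theta')\ge0.
\]
We first consider the range $\e\le\delta\le\Delta$. By
Lemmas~\ref{lem:compare} and~\ref{lem:bootstrap}, replacing $T_N$
by~$T_N^\rho$ costs at most
\[
CB(0)C_\rho\bigl(C_\rho\Delta+N_0^{-1/6}\bigr)\log X\le C\log X.
\]
By Lemma~\ref{lem:positive}(b), restoring the terms with $|N|<N_0$
costs at most $CB(0)\rho^{-2}\log X$. The completed sum is
non-negative by Lemma~\ref{lem:positive}(a). So this range contributes
at least $-C\log X$ to~$\Sigma$.

In the range $\delta\ge\Delta$, the terms with $|N|<N_0$ are bounded
as $X\to\infty$. We restore them, use the identity in
Lemma~\ref{lem:positive}(a), and keep only the chart of
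Lemma~\ref{lem:saddle}(a) and the frequencies in~$\Xi_R$. For
$\xi\in\Xi_R$ we have
$\int_\Delta^\infty\hat k(\delta\xi)\,\delta\,d\delta\gg R^{-2}$. Also
$F_X(\theta)\gg X$ for $|\theta|\le1/2X$, so Lemma~\ref{lem:saddle}(a)
gives
\[
\int_DW(\xi x)\,d\mu\ge\frac12\int_DF_X(\xi x-\theta_\xi)\,d\mu
\gg\frac{\log X}{R}.
\]
Summing over $\Xi_R$ and adding the two ranges, we find that
\[
\Sigma\ge(cR-C)\log X.
\]
For large~$R$ this contradicts~\eqref{eqn:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
If the conclusion fails, then Theorem~\ref{thm:arith}
gives~\eqref{eqn:key} for a non-zero multiple of~$P$.
Theorem~\ref{thm:analytic}, applied to that multiple, says that this
is impossible.
\end{proof}

\appendix

\section{Proof of the Comparison Estimate}
\label{sec:appendix}

\begin{proof}[Proof of Lemma~$\ref{lem:compare}$]
Here all constants may depend on~$\rho$. We work in one chart, with
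exponent~$e$ and cut-off function~$\chi$. It suffices to prove that
\begin{equation}
\label{eqn:coarse}
\delta^2\bigl(T_N^\rho(\delta)-T_N(\delta)\bigr)
\ll\frac{n_N(C\delta)+\delta^2}{N\delta}
\quad\text{for $1/N\le\delta\le1$,}
\end{equation}
and that for $\e\le1/N$,
\begin{multline}
\label{eqn:fine}
\int_\e^{1/N}(T_N^\rho-T_N)\,\delta\,d\delta\\
\ll n_N(C/N)\Bigl(1+N^{-1/5}\log\frac2\e\Bigr)+N^{-7/6}\log\frac2\e.
\end{multline}

For \eqref{eqn:coarse}, we substitute $t'=t+v/N$. Then
$Nx(t)+dx_t(v)=Nx(t')+O(1/N)$, and the fiber metric changes by
$O(1/N)$. So the kernel changes by $O(N^{-1}\delta^{-5})$, and only at
points where $Nx(t')$ is within $C\delta$ of~$\ZZ^4$.
By~\eqref{eqn:area}, these points have $\mu$-measure
$\ll\delta^2n_N(C\delta)$. The density $\chi\ell^2$ changes by
$O(\ell^2/N\delta)$, except when $e\ge2$ and $|t'|\le C\delta$. There
it changes by $O(\delta/N)$ on a set of area $O(\delta^2)$, while the
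kernel is $O(\delta^{-4})$. This proves~\eqref{eqn:coarse}.

For \eqref{eqn:fine}, put
\[
J(z)=\int_\e^{1/N}\delta^{-3}k(z/\delta)\,d\delta,\qquad
\Lambda(y)=\log^+\frac{1}{N\max\{y,\e\}}.
\]
The function $J$ is supported in $|z|\le1/N$, and it satisfies
$J\ll\max\{|z|,\e\}^{-2}$ and $|\nabla J|\ll\max\{|z|,\e\}^{-3}$. Its
integral over an affine plane at distance~$y$ from the origin is
\[
I(y)=k_0\Lambda(y)+O(1)\ll\log(2/\e),
\]
where $k_0$ is the integral of~$k$ over a plane through the origin.
For $\lambda\in\ZZ^4$, write $z(t)=Nx(t)-\lambda$. We must compare
\begin{equation}
\label{eqn:two}
\iint J\bigl(z(t)+dx_t(v)\bigr)\gamma(v)\,d^2v\;\chi\,d\mu
\qquad\text{and}\qquad
\int J\bigl(z(t)\bigr)\,\chi\,d\mu.
\end{equation}
We divide the first integral into two parts.

\medskip\noindent
\textbf{Case 1: $e\ge2$ and $|t|^e\le N^{-4/5}$.}
Only $O(N^{4/5})$ vectors $\lambda$ occur. Where $|z|\ge2\rho\ell$,
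the inner integral is $\ll\max\{|z|,\e\}^{-2}$ and vanishes for
$|z|>2/N$. By~\eqref{eqn:area}, this set contributes
$\ll N^{-2}\log(2/\e)$. Where $|z|<2\rho\ell$, the inner integral is
$\ll\ell^{-2}\log(2/\e)$. By~\eqref{eqn:area} again, this second set
has area $O(N^{-2})$ in each dyadic annulus with $|t|\ge1/N$, and so
it has total area $O(N^{-2}\log N)$. The sum over all~$\lambda$ is
therefore $\ll N^{-7/6}\log(2/\e)$.

\medskip\noindent
\textbf{Case 2: all other $t$.}
Put $\eta=N^{-1/5}$. Here $1/N\ll\eta\ell$, and on discs of radius
$O(1/N)$ the derivative $dx$ is constant up to a relative error
$O(\eta)$. Define $v_t$ by requiring $z(t)+dx_t(v_t)$ to be orthogonal
to $\im dx_t$, and let $y_t$ be the length of this vector. The inner
integral in~\eqref{eqn:two} equals
\[
\ell(t)^{-2}\bigl(\gamma(v_t)+O(\eta)\bigr)I(y_t).
\]
It vanishes unless $v_t=O(1)$ and $y_t\le1/N$.

Within distance $O(1/N)$ of such a point, the map $t\mapsto v_t$ has
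derivative $-N(1+O(\eta))$. So it has a unique zero~$t_1$ there, and
$y_{t_1}\ll1/N$. For a given~$\lambda$, the discs of radius~$1/N$
about distinct zeros are disjoint. Each of them contains a set of
$\mu$-measure $\gg N^{-4}$ on which $|z|\ll1/N$. By~\eqref{eqn:area},
the number of pairs $(\lambda,t_1)$ is thus $\ll N^2n_N(C/N)$.

Fix such a pair. Its contribution to the first integral
in~\eqref{eqn:two} is at most
\[
\int_{|t-t_1|\le C/N}
\Bigl(\chi(t_1)\gamma\bigl(N(t-t_1)\bigr)+C\eta\Bigr)I(y_t)\,d^2t.
\]
On this disc we have $y_t\asymp|h(t)|/\ell(t_1)^2$, where
\[
h=(Nx-\lambda)\wedge\partial_1x\wedge\partial_2x.
\]
The functions~$h$ lie in a fixed five-dimensional space, and they are
non-zero by Lemma~\ref{lem:saddle}(b). So Lemma~\ref{lem:remez} shows
that $\log^+(y_{t_1}/y_t)$ has bounded mean on the disc. Since
$\Lambda(y_t)\le\Lambda(y_{t_1})+\log^+(y_{t_1}/y_t)$, the
contribution is at most
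\[
N^{-2}\Bigl(\chi(t_1)I(y_{t_1})+C+C\eta\log\frac2\e\Bigr).
\]

On the other hand, on the disc $|t-t_1|\le1/N$ we have
\[
z(t)=z(t_1)+N\,dx_{t_1}(t-t_1)+O\bigl(\eta N\ell(t_1)|t-t_1|\bigr),
\]
and the first two terms on the right are orthogonal. Our bounds for
$J$ and $\nabla J$ show that this disc contributes at least
\[
N^{-2}\Bigl(\chi(t_1)I(y_{t_1})-C\eta\log\frac2\e\Bigr)
\]
to the second integral in~\eqref{eqn:two}, whose integrand is
non-negative everywhere. Subtracting and summing over the pairs
$(\lambda,t_1)$ completes the proof of~\eqref{eqn:fine}.
\end{proof}

\end{document}
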